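\documentclass{amsart}

\usepackage{amsmath,amssymb}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\short}{\widehat}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\title{Universal lattices have polynomial Dehn functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that $\SL(n,\Z[x_1,\dots,x_m])$ satisfies a polynomial isoperimetric inequality when $n\ge m+9$, and that the same holds with $\Z[1/a]$ or $\F_p$ in place of $\Z$. It follows that every finitely generated linear group is a subgroup of a finitely presented linear group with polynomial Dehn function. We use algebraic $K$-theory to construct fillings by matrices of polynomially large dimension, then use a sieve and a repeated subdivision to bring the dimension back to $n$.
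\end{abstract}
\maketitle

\section{Introduction}

The Dehn function of a finitely presented group counts the relations needed to prove that a word of length $\ell$ is trivial. In a group of matrices, one can check that a word is trivial by multiplying it out, but this computation gives no short derivation from the relations, and sometimes there is none.

The basic example is $\SL(n,\Z)$. Its Dehn function is linear for $n=2$ and exponential for $n=3$ \cite{ECHLPT}, and Thurston conjectured that it is quadratic for $n\ge 4$. Young found the first polynomial bound, a quartic one for $n\ge 5$ \cite{Young09}, and later improved it to a quadratic bound \cite{Young13}. Leuzinger and Young \cite{LY} then proved the conjecture, along with its analogue for all irreducible nonuniform lattices in semisimple Lie groups of real rank at least $3$. Polynomial filling inequalities for $S$-arithmetic groups are due to Bestvina, Eskin, and Wortman \cite{BEW} and to Sauer and Weis \cite{SW}. All of these results concern rings of Krull dimension one, where the group is a lattice acting on a product of symmetric spaces and buildings.

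Over rings of higher dimension, this geometry is not available. The main examples are the groups $\SL(n,\Z[x_1,\dots,x_m])$. They are called \emph{universal lattices}, after Shalom \cite{Shalom}, because they map onto lattices such as $\SL(n,\Z[1/p])$ and $\SL(n,\F_p[t])$. Suslin \cite{Suslin} proved that they are generated by elementary matrices when $n\ge 3$. For large $n$ they are finitely presented, by the work of Rehmann and Soul\'e \cite{RS} and Krsti\'c and McCool \cite{KM} together with the stability and homotopy invariance of $K_2$. For small $n$ this can fail: $\SL(3,\Z[x])$ is not finitely presented \cite{KM,BMW}. These results do not give polynomial estimates, and we know of no earlier polynomial isoperimetric inequality for $\SL(n,\Z[x])$, for any $n$.

We prove the following.

\begin{thm}\label{thm:main}
Let $\Lambda$ be $\F_p$ for a prime $p$, or $\Z[1/a]$ for an integer $a\ge 1$, and let $R=\Lambda[x_1,\dots,x_m]$. If $n\ge m+9$, then $\SL(n,R)$ is finitely presented and there is a $C$ such that
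$$\delta_{\SL(n,R)}(\ell)\lesssim \ell^C.$$
\end{thm}

Along the way, we bound the word metric. This is a quantitative form of Suslin's theorem (for an algorithmic form, see \cite{PW}) and a polynomial analogue of the theorem of Lubotzky, Mozes, and Raghunathan \cite{LMR}.

\begin{thm}\label{thm:length}
For $R$ and $n$ as above, the word length of $g\in \SL(n,R)$ is bounded by a polynomial in the degrees of the entries of $g$ and the number of digits in their coefficients.
\end{thm}

Birget, Ol'shanskii, Rips, and Sapir \cite{BORS} showed that a finitely generated group with word problem in NP embeds in a group with polynomial Dehn function. This applies to linear groups, but the larger group is built from a machine, and their construction does not provide a faithful linear representation of it. Theorem~\ref{thm:main} gives an embedding that stays within linear groups.

\begin{cor}\label{cor:embed}
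Every finitely generated group of matrices over a field is a subgroup of a finitely presented group which is linear over a field of the same characteristic and has polynomially bounded Dehn function.
\end{cor}

Our argument uses compactness, so it gives no explicit value of $C$. In particular, it does not decide whether universal lattices have quadratic Dehn functions. Young's theorem for $\SL(n,\Z)$ is used as a base case.

Section~\ref{sec:prelims} fixes notation and states the results we quote, and Section~\ref{sec:overview} outlines the argument. The proofs occupy Sections~\ref{sec:sieve}--\ref{sec:loops}.

\section{Preliminaries}\label{sec:prelims}

Given a presentation of a group, the \emph{area} of a word representing the identity is the least number of conjugates of relators and their inverses whose product is freely equal to it. If the presentation is finite, the Dehn function $\delta(\ell)$ is the largest area of such a word of length at most $\ell$. Whether $\delta$ is polynomially bounded does not depend on the presentation. We write $[g,h]=ghg^{-1}h^{-1}$.

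The rings $\Lambda$ and $R$ are fixed throughout, and $\dim R\le m+1$. A bar denotes the effect of setting $x_1=\dots=x_m=0$. A quantity is \emph{polynomial in $\ell$}, where $\ell\ge 2$, if it is at most $\ell^C$. Here, and in the word ``bounded,'' constants may depend on $R$, $n$, and constants already chosen. They never depend on the auxiliary dimension $N$ which appears below.

We first define a notion of size. For a nonzero polynomial $f$ with integer coefficients, let $|f|=\deg f+\log_2\|f\|_1$, where $\|f\|_1$ is the sum of the absolute values of the coefficients; let $|0|=0$. Write $\Lambda$ as $\Z/p$ or as $\Z[z]/(az-1)$. A polynomial ring $A$ over $\Lambda$ is then a quotient $\Z[X]/(\varphi)$, where $X$ is a finite set of variables and $\varphi$ is $p$ or $az-1$. The \emph{size} $|r|$ of $r\in A$ is the least size of a lift of $r$ to $\Z[X]$.

The size of a matrix is the maximum of $2$, its two dimensions, and the sizes of its entries. An element of $\GL(\infty,A)=\bigcup_N\GL(N,A)$ is measured in the smallest $\GL(N,A)$ that contains it. There are only finitely many matrices of size at most $\ell$. Their minors have size polynomial in $\ell$, and so does a product of $\ell$ of them.

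\begin{lemma}[Aschenbrenner]\label{lem:linear}
Let $A$ be a polynomial ring over $\Lambda$ in a fixed number of variables, and let $P$ be a matrix over $A$ of size at most $\ell$. The kernel of $P$ is generated by the columns of a matrix of size polynomial in $\ell$. If $b$ has size at most $\ell$ and $Pv=b$ has a solution, then it has a solution of size polynomial in $\ell$.
\end{lemma}
\begin{proof}
By adjoining the columns of $\varphi I$ to a lift of $P$, we may work over $\Z[X]$. For a single equation, Theorems A and B of \cite{Asch} bound the degrees of a solution, and of generators of the kernel, by a polynomial in the degrees and logarithmic heights of the data. To treat a system of $k$ equations, multiply the $i$th by $u^iv^{k-i}$, where $u,v$ are new variables, and add. Setting $u=v=0$ in a solution of this one equation gives a solution of the system.

Once degrees are bounded, we have a system over $\Z$ with polynomially many equations, unknowns, and digits. Such a system has a kernel basis, and a solution if there is one, with polynomially many digits \cite[Ch.~5]{Schrijver}.
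\end{proof}

In particular, inverses and one-sided inverses can be taken to have polynomial size.

For a commutative ring $A$, the Steinberg group $\St(n,A)$ has generators $e_{ij}(r)$, for $1\le i\ne j\le n$ and $r\in A$, and relations
\begin{align}
\notag e_{ij}(r)e_{ij}(s)&=e_{ij}(r+s),\\
\label{eq:steinberg} [e_{ij}(r),e_{kl}(s)]&=1 &&\text{if $j\ne k$ and $i\ne l$,}\\
\notag [e_{ij}(r),e_{jk}(s)]&=e_{ik}(rs) &&\text{if $i\ne k$.}
\end{align}
We use the same symbols for the elementary matrices, which generate $E(n,A)\subset\SL(n,A)$. Let $K_2(n,A)$ be the kernel of $\St(n,A)\to E(n,A)$. The ring $A$ has \emph{stable rank at most $s$} if, whenever $a_0,\dots,a_s$ generate the unit ideal, so do $a_1+r_1a_0,\dots,a_s+r_sa_0$ for some $r_i\in A$. We will use the following known results. All homology has integer coefficients.

\begin{thm}\label{thm:quoted}
Let $A$ be a commutative ring. In (1)--(3), suppose that $A$ has stable rank at most $s$.
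\begin{enumerate}
\item \cite{Bass,Vas} If $n\ge s+2$, then $\GL(n,A)\to K_1(A)$ is onto, with kernel $E(n,A)$.
\item \cite{vdK76} If $n\ge s+2$, then $K_2(n,A)\to K_2(n+1,A)$ is onto.
\item \cite{vdK80,RWW} If $n\ge 2i+s$, then $H_i(\GL(\infty,A),\GL(n,A))=0$.
\item \cite{vdK77} If $n\ge 4$, then $\GL(n,A)$ acts on $\St(n,A)$ by automorphisms, naturally in $A$, so that the image of each $w\in\St(n,A)$ acts as conjugation by $w$.
\item \cite{Q76} For any $A$-module $M$, the inclusion of $\GL(\infty,A)$ in $\bigcup_t M^t\rtimes \GL(t,A)$ is an isomorphism on homology.
\end{enumerate}
\end{thm}

Quillen proves (5) for $M$ free of finite rank. The case of any free module follows by taking direct limits, and the general case by applying this degreewise to a free simplicial resolution of $M$.

We will turn such statements into estimates by applying them to sequences, a device related to the compactness arguments in \cite{vdDS,Morris}. A \emph{polynomial sequence} is a sequence indexed by $\ell\ge 2$ whose $\ell$th term has size at most $\ell^C$, for some $C$ depending on the sequence. Let $\cR$ be the ring of polynomial sequences in $R$. By Lemma~\ref{lem:linear}, $\GL(n,\cR)$ is the group of polynomial sequences in $\GL(n,R)$.

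Let $G=\GL(\infty,R)$ and let $\bG$ be the group of polynomial sequences in $G$. The dimensions of the matrices in such a sequence can grow with $\ell$, so $\bG$ is larger than $\GL(\infty,\cR)$. Between the two lies the group $\bG_b$ of polynomial sequences whose terms differ from $I$ in a bounded number of columns.

For a subgroup $H\subset G$, let $C_*(H)$ be the unnormalized bar complex. The size of a cell $[g_1|\cdots|g_k]$ is the largest size of a $g_i$, and its \emph{width} is the number of columns in which some $g_i$ differs from $I$. We write chains as sums of cells with signs, allowing repetitions. The \emph{length} of a chain $c$ is the number of terms, and its \emph{norm} $\|c\|$ is the sum of their sizes.

\begin{lemma}\label{lem:transfer}
Let $H\subset G$ be a subgroup and let $\bH$ be the group of polynomial sequences in $H$.
\begin{enumerate}
\item If $H_i(\bG,\bH)=0$ for $i\le k$, there are homomorphisms $\eta:C_i(G)\to C_{i+1}(G)$ for $i\le k$, vanishing on $C_i(H)$, such that $\|\eta c\|$ is polynomial in $\|c\|$ and
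$$c-\partial\eta c-\eta\partial c\in C_i(H).$$
\item If $H=\GL(n,R)$ and $H_i(\bG_b,\bH)=0$ for $i\le k$, then for each $w$ there are such maps defined on the subcomplex spanned by the cells of width at most $w$.
\end{enumerate}
\end{lemma}
\begin{proof}
We prove (2); for (1), ignore the widths. Fix $i\le k$ and $b$. We claim that there is a $C$ such that any relative $i$-cycle $z$ of length and width at most $b$, with cells of size at most $\ell$, is a relative boundary of a chain of length and width at most $C$, with cells of size at most $\ell^C$.

For each $\ell$, there are finitely many such $z$. Let $z_\ell$ be one which requires the largest $C$, possibly $C=\infty$. The $z_\ell$ fall into finitely many types, where a type records the number of terms, their signs, which faces are equal, and which faces lie in $C_*(H)$. Fix a type, and at the indices of other types, use cells made of identity matrices. This produces a relative cycle for $(\bG_b,\bH)$. It is a relative boundary, and evaluating a filling at each $\ell$ gives one $C$ for all $z_\ell$ of this type. This proves the claim.

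Now define $\eta$ by induction on dimension, so that it takes each cell of width at most $w$ to a chain of bounded length and width. If $\sigma$ is a cell not in $C_*(H)$, then $\sigma-\eta\partial\sigma$ is a relative cycle of bounded length and width, and we let $\eta\sigma$ be the filling given by the claim.
\end{proof}

\section{Overview of proof}\label{sec:overview}

The argument for $\SL(n,\Z)$ in \cite{Young09} has two parts. First, a disc in the symmetric space reduces an arbitrary loop to Steinberg relations with large coefficients. Second, large elementary matrices are replaced by short words, called shortcuts, for which these relations have small area. We keep this division. The second part is combinatorial, and we carry it out for $R$ in Section~\ref{sec:shortcuts}. The symmetric space is replaced by the following estimate.

\begin{prop}\label{prop:key}
Let $n\ge m+8$ and $k\in\{1,2\}$. If $z\in C_k(\GL(n,R))$ is a cycle, then there is a $c\in C_{k+1}(\GL(n,R))$ such that $\partial c=z-\bar z$ and $\|c\|$ is polynomial in $\|z\|$.
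\end{prop}

The case $k=1$ gives Theorem~\ref{thm:length}. For $k=2$, we use the fact that a word representing the identity commutes with every other word at polynomial cost. Such a word is therefore controlled by a $2$-cycle, and the proposition lets us exchange it for a word over $\Lambda$.

Without the bound on $\|c\|$, the proposition follows from two classical facts: $K_i(R)=K_i(\Lambda)$, and homological stability. We need polynomial versions of both. In Section~\ref{sec:stable}, we adapt Quillen's proof of the first to polynomial sequences of modules. This gives a chain $c$ of polynomial norm in $\GL(N,R)$, where $N$ is itself polynomial in $\|z\|$.

The main difficulty is to return from $N$ to $n$. Stability lowers the dimension one step at a time, and each step may multiply the number of cells by a constant and raise their sizes to a power. We deal with these two losses separately. To control the number of cells, we halve the width at each step, so that only $O(\log N)$ steps are needed (Section~\ref{sec:compress}). To control the sizes, we show that all the new columns, at every step, can be chosen from one fixed set of vectors of polynomial size (Section~\ref{sec:sieve}).

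\section{Constructing vectors in general position}\label{sec:sieve}

A \emph{frame} is a sequence of vectors in $R^N$ which is linearly independent modulo every maximal ideal. Equivalently, the matrix with these columns has a left inverse. In this section, we show that frames can be extended with no increase in the size of their entries. The proof is a quantitative version of the sieve of Ekedahl \cite{Ekedahl} and Poonen \cite{Poonen}.

\begin{lemma}\label{lem:components}
If an ideal of $R$ is generated by at most $m+2$ elements of size at most $\ell$, then its number of minimal primes is polynomial in $\ell$.
\end{lemma}
\begin{proof}
Lifting the generators and adding $\varphi$, we obtain an ideal $J=(g_1,\dots,g_t)$ of $\Z[X]$ with $t\le m+3$. By B\'ezout's inequality, $J$ has polynomially many minimal primes over $\Q$ and over each finite prime field. It remains to count the prime numbers $\pi$ which lie in a minimal prime of $J$. Each of these is a zero divisor modulo $J$.

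By Hermann's bound \cite{Hermann} (see also \cite{Asch}), the syzygies of the $g_i$ over any field are generated in degree at most $d$, where $d$ is polynomial in $\ell$. Consider the integer matrix of the map $(y_i)\mapsto\sum y_ig_i$ on tuples of degree at most $d$, and choose a nonzero minor of maximal order. It has polynomially many prime factors. If $\pi$ is not one of them, then the matrix has the same rank modulo $\pi$, so every syzygy modulo $\pi$ lifts to a syzygy over $\Z[X]$. If now $\pi f=\sum y_ig_i$, we can subtract a syzygy to make every $y_i$ divisible by $\pi$, so $f\in J$. Thus $\pi$ is not a zero divisor modulo $J$.
\end{proof}

Let $\theta=(m+1.9)/(m+2)$ and let $D$ be a large integer. A \emph{random element} of $R$ will mean a polynomial in $x_1,\dots,x_m$ of degree less than $D$, whose coefficients are independent and uniform in $\{0,\dots,2^D-1\}$. For large $D$, its size is at most $3D$.

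If $\fp\subset R$ is a prime ideal, $q=\#(R/\fp)\le\infty$, and $r$ is random, then for every $f\in R$,
\begin{equation}\label{eq:atom}
\Pr[r\equiv f \bmod \fp]\le \min\{q,2^D\}^{-\theta}.
\end{equation}
If $R/\fp$ has characteristic $0$ or greater than $2^D$, this follows by varying the constant term. Otherwise, let $\pi$ be the characteristic. The span of the monomials of degree at most $j$ in $R/\fp$ grows strictly with $j$ until it is the whole ring. So there are $\min\{D,\log_\pi q\}$ monomials of degree less than $D$ which are independent over $\F_\pi$. Each of their coefficients lies in a given class modulo $\pi$ with probability at most $\pi^{-1}+2^{-D}$. When $D$ is large, this is at most $\pi^{-\theta}$ for all $\pi\le 2^D$, and \eqref{eq:atom} follows.

Call a prime ideal \emph{small} if $q\le 2^D$ and \emph{large} otherwise. At most $q^m$ maximal ideals have a residue field of order $q$, so we can handle the small ones by summing \eqref{eq:atom}. For the large ones, we use dimension.

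\begin{lemma}\label{lem:large}
Let $\Delta,f_1,\dots,f_{m+2}\in R$ have size at most $\ell$, and let $r_1,\dots,r_{m+2}$ be independent random elements. The probability that some large maximal ideal contains every $\Delta r_i-f_i$ but does not contain $\Delta$ is at most $(\ell+D)^C2^{-\theta D}$.
\end{lemma}
\begin{proof}
Let $J_i=(\Delta r_1-f_1,\dots,\Delta r_i-f_i)$, with $J_0=0$. Say that step $i$ fails if $\Delta r_i-f_i$ lies in a large minimal prime of $J_{i-1}$ which does not contain $\Delta$. By Lemma~\ref{lem:components} and \eqref{eq:atom}, the probability that some step fails satisfies the stated bound.

Suppose that no step fails and that $\fm$ is a maximal ideal as in the statement. Choose $\fm\supset\fp_{m+2}\supset\dots\supset\fp_0$, with $\fp_i$ a minimal prime of $J_i$. Each $\fp_i$ is large and omits $\Delta$, so $\Delta r_i-f_i$ lies in $\fp_i$ but not in $\fp_{i-1}$. This contradicts $\dim R\le m+1$.
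\end{proof}

\begin{lemma}\label{lem:sr}
The ring $\cR$ has stable rank at most $m+2$.
\end{lemma}
\begin{proof}
Let $a_0,\dots,a_{m+2}\in R$ have size at most $\ell$ and generate the unit ideal. Let $D$ be the maximum of $\ell$ and a large constant, and choose $r_1,\dots,r_{m+2}$ at random. A maximal ideal that contains every $a_i+r_ia_0$ cannot contain $a_0$. The probability that there is a small such ideal is at most
$$\sum_{q\ge 2}q^{m-\theta(m+2)}=\sum_{q\ge2}q^{-1.9}<0.9.$$
By Lemma~\ref{lem:large}, the probability that there is a large one is less than $0.1$. So the $a_i+r_ia_0$ generate the unit ideal for some $r_i$ of size at most $3D$. By Lemma~\ref{lem:linear}, we can write $1$ as a combination of them with coefficients of polynomial size. Apply this to each term of a sequence.
\end{proof}

\begin{lemma}\label{lem:genpos}
For every $t$, the following holds for all sufficiently large $\nu$. Let $N\ge \nu$ and $S\ge 10N$. Let $A_1,\dots,A_t$ be frames in $R^N$, each with at most $N-\nu$ vectors, whose entries have size at most $S$. Then there is a $v\in R^N$, with entries of size at most $S$, such that each $(A_j,v)$ is a frame.
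\end{lemma}
\begin{proof}
Let $D=\lfloor S/3\rfloor\ge 3N$ and choose the coordinates of $v$ independently at random. Let $A$ be one of the frames. We bound the probability that $v$ lies in the span of $A$ modulo some maximal ideal $\fm$.

For each $\fm$, there is a set $J$ of rows such that the square submatrix $A_J$ has determinant $\Delta\notin\fm$. If $v$ is in the span of $A$ modulo $\fm$, then Cramer's rule gives
\begin{equation}\label{eq:cramer}
\Delta v_i\equiv \bigl(A\operatorname{adj}(A_J)v_J\bigr)_i \pmod{\fm}\qquad\text{for all $i\notin J$.}
\end{equation}
There are at least $\nu$ such $i$, and the right side involves only the coordinates $v_J$ of $v$ in $J$. By \eqref{eq:atom}, the small ideals contribute a probability of at most $\sum_{q\ge 2}q^{m-\theta\nu}$.

For the large ideals, fix $J$, condition on $v_J$, and apply Lemma~\ref{lem:large} to $m+2$ of the congruences \eqref{eq:cramer}. Summing over $J$ gives at most $2^NS^C2^{-\theta D}\le S^C2^{-D/2}$. When $\nu$ is large, both contributions are less than $1/(2t)$.
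\end{proof}

We will also need to complete frames to bases.

\begin{lemma}\label{lem:complete}
Let $\nu$, $N$, and $S$ be as in Lemma~\ref{lem:genpos}, with $t\ge 2$. Any frame of $N-\nu$ vectors with entries of size at most $S$ forms the last $N-\nu$ columns of an element of $\GL(N,R)$ of size polynomial in $S$.
\end{lemma}
\begin{proof}
Suppose that $(A,v)$ is a frame with entries of size at most $S$ and that $u$ is a vector of $A$. Choose a left inverse of polynomial size, and let $u^*$ and $v^*$ be its rows dual to $u$ and $v$. Then $I+(v-u)(u^*-v^*)$ is an involution of polynomial size which exchanges $u$ and $v$ and fixes the other vectors of $A$.

Start with the given frame and the last $N-\nu$ columns of $I$. For $i=1,\dots,N-\nu$, use Lemma~\ref{lem:genpos} to find a vector which extends both current frames, and exchange it for the $i$th vector of each. All entries still have size at most $S$, and at the end the two frames are equal. The required matrix is thus a product of $2(N-\nu)$ involutions, whose sizes are bounded by a single polynomial in $S$.
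\end{proof}

\section{Filling cycles with large matrices}\label{sec:stable}

In this section, we prove a polynomial version of homotopy invariance.

\begin{prop}\label{prop:stable}
If $\bH$ is the group of polynomial sequences in $\GL(\infty,\Lambda)$, then $H_i(\bG,\bH)=0$ for $i\le 2$.
\end{prop}

We follow Quillen's argument with graded modules \cite[\S6]{Q73}, and use the additivity, resolution, localization, and cofinality theorems in their usual forms \cite{Q73,Weibel}. The d\'evissage theorem does not apply, because our filtrations have unbounded length. Lemma~\ref{lem:devissage} takes its place.

Let $A$ be a polynomial ring over $\Lambda$. Let $\cM(A)$ be the category whose objects are sequences $M=(M_\ell)$ of $A$-modules given by polynomial sequences of presentation matrices. A morphism is a sequence of homomorphisms which can be given on generators by a polynomial sequence of matrices. By Lemma~\ref{lem:linear}, termwise kernels and cokernels exist in $\cM(A)$ and have their universal properties, and a termwise bijection is an isomorphism. So $\cM(A)$ is abelian. We usually suppress the index $\ell$; a ``polynomially bounded integer'' is then a sequence $e=(e_\ell)$ with $e_\ell\le\ell^C$.

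Let $\cF(A)\subset \cM(A)$ be the full subcategory of objects with no relators. These are projective, by Lemma~\ref{lem:linear}. If an object with presentation matrix $P$ is termwise projective, then the linear equation $PQP=P$ has a solution $Q$ of polynomial size, so the object is a summand of an object of $\cF(A)$. Since $A$ has finite global dimension, every object has a finite resolution by such summands. By resolution and cofinality,
\begin{equation}\label{eq:resolution}
K_i(\cF(A))\cong K_i(\cM(A))\qquad\text{for $i\ge 1$.}
\end{equation}

Give the variables of $A$ degree $1$. We define an abelian category $\cG(A)$ in the same way, using graded modules whose generators have nonnegative, polynomially bounded degrees. Taking homogeneous components in Lemma~\ref{lem:linear} shows that every object of $\cG(A)$ has a finite resolution by summands of graded free objects. Let $\cV$ be the category of projective objects of $\cG(\Lambda)$.

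We handle long filtrations by a finite form of the Eilenberg swindle, as in the $K$-theory of infinite products \cite{Carlsson}. Suppose that $0=M_0\subset M_1\subset\dots\subset M_e=M$, where $e$ is polynomially bounded and the $M_j$ are generated by matrices of uniformly polynomial size. Let $\Sigma M=\bigoplus_{j<e}M_j$ and $\gr M=\bigoplus_j M_j/M_{j-1}$. Summing the inclusions $M_{j-1}\subset M_j$ gives one exact sequence
\begin{equation}\label{eq:stack}
0\to \Sigma M\to \Sigma M\oplus M\to \gr M\to 0.
\end{equation}
If its terms are exact functors of $M$, then additivity shows that $M\mapsto M$ and $M\mapsto\gr M$ induce the same map on $K$-groups. The bound on $e$ may depend on $M$, since we can restrict to the subcategories where $e_\ell=\ell^C$ suffices and take the direct limit over $C$.

\begin{lemma}\label{lem:graded}
The functor $V\mapsto A\otimes_\Lambda V$ induces isomorphisms $K_i(\cV)\to K_i(\cG(A))$ for $i\ge 0$.
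\end{lemma}
\begin{proof}
By resolution, we may restrict to projective objects $P$ of $\cG(A)$. The functor $P\mapsto P/A_+P$, where $A_+$ is the ideal of elements of positive degree, gives a left inverse. Filter $P$ by the submodules generated in degree less than $j$. These depend exactly on $P$, and $\gr P$ is naturally isomorphic to $A\otimes_\Lambda(P/A_+P)$. By \eqref{eq:stack}, the left inverse is also a right inverse.
\end{proof}

Let $B=R[x_0]$. Setting $x_0=1$ gives an exact functor $\cG(B)\to\cM(R)$. Let $\cT$ be its kernel.

\begin{lemma}\label{lem:quotient}
The induced functor $\cG(B)/\cT\to\cM(R)$ is an equivalence. Each object of $\cT$ is annihilated by $x_0^e$ for a polynomially bounded $e$.
\end{lemma}
\begin{proof}
The induced functor is exact and kills no nonzero object, so it is faithful. Homogenizing a presentation shows that it is essentially surjective.

Let $M,M'\in \cG(B)$ have presentation matrices $P,P'$. A morphism between their images is given by matrices $U,U'$ over $R$ such that $UP=P'U'$ at $x_0=1$. By Lemma~\ref{lem:linear}, we can take $U'$, as well as $U$, to have polynomial size. Let $M(-e)$ be $M$ with its degrees raised by $e$. For a polynomially bounded $e$, we can homogenize $U$ and $U'$ to get a morphism $M(-e)\to M'$. Since $x_0^e:M(-e)\to M$ is invertible modulo $\cT$, the functor is full.

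Finally, if $M\in\cT$, then $I=PU'$ at $x_0=1$ for some $U'$ of polynomial size. Homogenizing this equation gives $x_0^eM=0$.
\end{proof}

Let $\cT'\subset \cT$ consist of the objects annihilated by $x_0$, so that $\cT'\cong\cG(R)$.

\begin{lemma}\label{lem:devissage}
The map $K_i(\cT')\to K_i(\cT)$ is onto for $i=0,1$.
\end{lemma}
\begin{proof}
Call a filtration $0=M_0\subset M_1\subset\cdots$ of $M\in\cT$ by graded submodules \emph{good} if it reaches $M$ after polynomially many steps, its terms are generated by matrices of uniformly polynomial size, and $x_0M_j\subset M_{j-1}$ for all $j$. Every $M$ has a good filtration, namely $M_j=\ker x_0^j$. By Lemma~\ref{lem:linear}, a good filtration induces good filtrations on subobjects and quotients.

Let $\cT_q$ be the category of objects of $\cT$ equipped with a $q$-tuple of good filtrations, so that $\cT_0=\cT$. It is an exact category, whose exact sequences are those of $\cT$ in which the subobject and the quotient carry the induced filtrations. Let $\cT'_q\subset\cT_q$ consist of the objects annihilated by $x_0$, and let $E_q$ be the cofiber of the map $K(\cT'_q)\to K(\cT_q)$ of connective spectra. We will show that $\pi_0E_0=\pi_1E_0=0$, in three steps.

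First, $\pi_0E_q=0$ for all $q$. Given $M\in\cT_q$, choose any good filtration $(M_j)$, and give each $M_j$ and $M_j/M_{j-1}$ the $q$ induced filtrations. Then \eqref{eq:stack} is exact in $\cT_q$. So $M$ has the same class in $K_0(\cT_q)$ as $\gr M$, which lies in $\cT'_q$.

Second, the forgetful map $\pi_1E_1\to\pi_1E_0$ is zero. There is an exact retraction $\cT_1\to\cT'_1$ which restricts scalars to $R$ and lets $x_0$ act as zero. It preserves polynomial size, because $B/(x_0^e)$ is free of rank $e$ over $R$. Hence $K_1(\cT_1)\to\pi_1E_1$ is onto. For $M\in\cT_1$, the sequence \eqref{eq:stack} formed from its given filtration is a sequence of exact functors to $\cT$. So $K_1(\cT_1)\to K_1(\cT)$ factors through $K_1(\cT')$, as required.

Third, the same map is onto. Omitting and repeating filtrations makes $[q]\mapsto\cT_{q+1}$ a simplicial exact category, augmented to $\cT$. Apply Waldhausen's construction $iS_\bullet$ \cite{Waldhausen}. An object of $S_r\cT$ is a flag $M^1\subset\dots\subset M^r$ with a choice of subquotients. Its lifts to $S_r\cT_{q+1}$ correspond to $Y^{q+1}$, where $Y$ is the set of good filtrations of $M^r$, and isomorphisms lift uniquely once their source is lifted. Since $Y$ is nonempty, the simplicial set $[q]\mapsto Y^{q+1}$ is contractible. Realizing first in the $q$ direction, we find that
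$$\bigl|[q]\mapsto K(\cT_{q+1})\bigr|\simeq K(\cT).$$
The same holds for $\cT'$, so $E_0\simeq|[q]\mapsto E_{q+1}|$. In the spectral sequence $\pi_tE_{q+1}\Rightarrow\pi_{q+t}E_0$, the rows $t\le 0$ vanish by the first step. Therefore $\pi_1E_1\to\pi_1E_0$ is onto, and $\pi_1E_0=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:stable}]
Let $s:\cV\to\cV$ raise degrees by one, and let $(\tau V)_j=\bigoplus_{i>j}V_i$ for $j\ge 0$. Then $\tau$ is an exact functor from $\cV$ to itself, and $\tau sV\cong\tau V\oplus V$ naturally. So $1-s_*$ is injective on $K_i(\cV)$.

By Lemma~\ref{lem:graded} and the exact sequence
$$0\to B\otimes sV\xrightarrow{x_0}B\otimes V\to R\otimes V\to 0,$$
the composition
$$K_i(\cV)\cong K_i(\cT')\to K_i(\cT)\to K_i(\cG(B))\cong K_i(\cV)$$
is $1-s_*$. Lemma~\ref{lem:devissage} then implies that $K_i(\cT)\to K_i(\cG(B))$ is injective for $i=0,1$. By Lemma~\ref{lem:quotient} and the localization sequence, $K_i(\cV)\to K_i(\cM(R))$ is onto for $i=1,2$. This map is induced by $V\mapsto R\otimes V$. By \eqref{eq:resolution}, $K_i(\cF(\Lambda))\to K_i(\cF(R))$ is therefore onto for $i=1,2$. It is injective because $R$ retracts to $\Lambda$.

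The category $\cF(R)$ is split exact. Its objects $(R^{\ell^C})_\ell$, for $C=1,2,\dots$, form a cofinal sequence, and the union of their automorphism groups is $\bG$. So the base component of its $K$-theory space is $B\bG^+$ \cite[IV.4.10 and IV.7.1]{Weibel}, and likewise that of $\cF(\Lambda)$ is $B\bH^+$. We have shown that $B\bH^+\to B\bG^+$ is $2$-connected, and the proposition follows.
\end{proof}

\section{Reducing the dimension}\label{sec:compress}

We now convert chains in $\GL(N,R)$ to chains in $\GL(n,R)$. We first reduce to bounded width, and then apply Lemma~\ref{lem:transfer}.

Let $b_0=1$ and $b_j=(6j+1)(j+1)b_{j-1}$. Fix $\nu\ge n$ so that Lemma~\ref{lem:genpos} holds with $t=12b_2$, and let $N\ge\nu$. Let $\widetilde C_*$ be the homogeneous bar complex of $\GL(N,R)$. Its simplices are the tuples $(g_0,\dots,g_j)$, and its quotient by the left action of $\GL(N,R)$ is $C_*(\GL(N,R))$.

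The \emph{support} of a simplex is the set of $i>\nu$ such that the $i$th columns of $g_0,\dots,g_j$ are not all equal, and its \emph{spread} is the cardinality of its support. The spread of a chain is the largest spread of its simplices. Supports are invariant under the left action, and a simplex of spread $w$ projects to a cell of width at most $\nu+w$.

\begin{lemma}\label{lem:subdivide}
Let $S\ge 10N$, $w\ge 1$, and $k\le 2$. Let $z\in\widetilde C_k$ be a cycle (reduced, if $k=0$) of length $L$ and spread at most $w$, whose vertices have size at most $S$. Then $z$ bounds a chain of length at most $N^CL$ and spread at most $3w$, whose vertices have size at most $S^C$.
\end{lemma}
\begin{proof}
Let $S^C\ge S$ be the bound in Lemma~\ref{lem:complete}. Call $g\in\GL(N,R)$ \emph{admissible} if it has size at most $S^C$ and the entries of its last $N-\nu$ columns have size at most $S$. Let $Z(u)\subset \widetilde C_*$ be spanned by the simplices of dimension at most $3$ and spread at most $u$ whose vertices are admissible.

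For each integer $u\ge 1$, we construct a chain map $T_u:Z(6u)\to Z(3u)$ which is the identity on $Z(u)$. For each $j$-simplex $\sigma$, it will satisfy two conditions:
\begin{itemize}
\item $T_u\sigma$ has length at most $b_j$ and spread at most $ju$;
\item its vertices agree with those of $\sigma$ in every column $i>\nu$ outside the support of $\sigma$.
\end{itemize}
We proceed by induction on $j$. If $\sigma\in Z(u)$, and in particular if $j=0$, let $T_u\sigma=\sigma$. Otherwise, let $J$ be the support of $\sigma$ and let $y=T_u\partial\sigma$. This is a cycle of length at most $(j+1)b_{j-1}$ and spread at most $(j-1)u$, and it has at most $12b_2$ vertices.

The last $N-\nu$ columns of each vertex of $y$ form a frame. Go through the indices $i\in J$ in increasing order. At each one, use Lemma~\ref{lem:genpos} to choose a vector $v_i$ which extends all of the current frames, and replace column $i$ of each frame by $v_i$. The results are again frames with entries of size at most $S$.

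Divide $J$ into consecutive blocks $J_1,\dots,J_6$ of at most $u$ elements each. For a vertex $g$ of $y$ and $1\le a\le 6$, let $f_a(g)$ be an admissible completion of the frame obtained from $g$ once the columns in $J_1\cup\dots\cup J_a$ have been replaced. Let $f_0(g)=g$. The final frames are all equal, so we can take $f_6$ to be constant.

The prism between $f_{a-1}$ and $f_a$ sends a simplex $(g_0,\dots,g_{j-1})$ of $y$ to
$$\sum_{i=0}^{j-1}(-1)^i\bigl(f_{a-1}(g_0),\dots,f_{a-1}(g_i),f_a(g_i),\dots,f_a(g_{j-1})\bigr).$$
The support of each term is contained in the union of $J_a$ and the support of the original simplex, so its spread is at most $ju$. The six prisms on $y$ have total boundary $f_6(y)-y$. Let $T_u\sigma$ be the cone on $f_6(y)$ from its only vertex, minus these prisms. This has boundary $y$ and satisfies both conditions.

Now compose the maps $T_u$ for $u=2^iw$, as $i$ decreases from $\lceil\log_2N\rceil$ to $0$. The composition is defined on every simplex of dimension at most $3$ with admissible vertices. It takes values in $Z(3w)$, fixes $z$, and multiplies lengths by at most $b_3^{\log_2N+2}$. Apply it to the cone on $z$ from $I$.
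\end{proof}

\begin{lemma}\label{lem:narrow}
There is a chain map $\Phi$ from $C_*(\GL(N,R))$ to itself, defined in degrees at most $3$, which is the identity on $C_*(\GL(n,R))$. For every $c$, the cells of $\Phi c$ have width at most $\nu+27$, and $\|\Phi c\|$ is polynomial in $N+\|c\|$.
\end{lemma}
\begin{proof}
We define an equivariant chain map on $\widetilde C_*$ which takes $j$-simplices to chains of spread at most $3^j$. Let it be the identity on simplices with empty support. These include the vertices and the lifts of cells of $C_*(\GL(n,R))$. Any other orbit of $j$-simplices contains a unique $\sigma$ with first vertex $I$. By induction, the length of $\Phi\partial\sigma$ and the sizes of its vertices are polynomial in $N$ and the sizes of the vertices of $\sigma$. Let $\Phi\sigma$ be the filling of $\Phi\partial\sigma$ given by Lemma~\ref{lem:subdivide} with $w=3^{j-1}$. There are only three inductive steps, so all bounds remain polynomial.
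\end{proof}

\begin{lemma}\label{lem:bounded}
If $n\ge m+8$, then $H_i(\bG_b,\GL(n,\cR))=0$ for $i\le 3$.
\end{lemma}
\begin{proof}
A relative cycle involves finitely many elements of $\bG_b$. Choose polynomially bounded $N_\ell$ and sets $\{1,\dots,n\}\subset I_\ell\subset\{1,\dots,N_\ell\}$ of bounded cardinality, so that the $\ell$th terms of these elements lie in $\GL(N_\ell,R)$ and agree with $I$ outside the columns in $I_\ell$. Let $O_\ell=\{1,\dots,N_\ell\}\setminus I_\ell$, and let $I_\ell(t)$ consist of the first $t$ positive integers not in $O_\ell$.

Let $P_t\subset \bG_b$ be the group of sequences whose $\ell$th term agrees with $I$ outside the columns in $I_\ell(t)$, and in which those columns vanish outside the rows in $I_\ell(t)\cup O_\ell$. Then $P_t\cong M^t\rtimes\GL(t,\cR)$, where $M$ is the $\cR$-module of polynomial sequences of vectors in $R^{O_\ell}$. The union $P=\bigcup_tP_t$ contains the given elements, and it contains $\GL(n,\cR)$ in the standard way. By Lemma~\ref{lem:sr} and parts (3) and (5) of Theorem~\ref{thm:quoted}, $H_i(P,\GL(n,\cR))=0$ for $i\le 3$. So the cycle is a relative boundary.
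\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
By Proposition~\ref{prop:stable} and Lemma~\ref{lem:transfer}(1), there is a chain $c_0\in C_{k+1}(G)$ of polynomial norm such that $z-\partial c_0$ is a chain over $\Lambda$. This chain is unchanged when we set the variables to zero, so $c_1=c_0-\bar c_0$ has boundary $z-\bar z$.

The chain $c_1$ lies in $\GL(N,R)$ for some $N\ge \nu$ which is polynomial in $\|z\|$. By Lemma~\ref{lem:narrow}, $c_2=\Phi c_1$ has the same boundary, polynomial norm, and bounded width. By Lemma~\ref{lem:bounded}, we can take $\eta$ as in Lemma~\ref{lem:transfer}(2), with $w=\nu+27$. Then $\eta\partial c_2=0$, so $c=c_2-\partial\eta c_2$ lies in $C_{k+1}(\GL(n,R))$. It has the required boundary and norm.
\end{proof}

\section{Constructing shortcuts}\label{sec:shortcuts}

In this section, we show that the Steinberg relations follow at polynomial cost from finitely many relations. For $R=\Z$, this was proved in \cite{Young09} using solvable Lie groups. We use instead an induction on degree, of the kind used in \cite{RS,KM} to prove finite presentability, arranged so that the degree grows geometrically.

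Write $R=\Z[X]/(\varphi)$ as before. Let $y$ be a new variable, and map $\Z[X,y]$ to $R$ by sending $y$ to $2$. Let $\Sigma$ be the finite set of letters $e_{ij}(\mu)$, where $\mu$ is a monomial in $X\cup\{y\}$ of degree at most $2$. Let $\Sigma_\Lambda\subset\Sigma$ consist of the letters which do not involve $x_1,\dots,x_m$.

\begin{lemma}\label{lem:shortcuts}
Let $n\ge 6$. There are words $\short e_{ij}(r)$ in $\Sigma$ representing $e_{ij}(r)$, for $r\in R$, and a finite set of relations which hold in $\SL(n,R)$, with the following properties. If $|r|,|s|\le\ell$, then $\short e_{ij}(r)$ has length polynomial in $\ell$, and each relation in \eqref{eq:steinberg}, with $\short e$ in place of $e$, has area polynomial in $\ell$. If $r\in\Lambda$, then $\short e_{ij}(r)$ is a word in $\Sigma_\Lambda$.
\end{lemma}
\begin{proof}
We start with monomials. Let $\Pi(L)$ be the presentation with generators $e_{ij}(\mu)$, for $\deg\mu\le L$, and with all the relations
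\begin{align}
\label{eq:commute} [e_{ij}(\mu),e_{kl}(\lambda)]&=1&&(j\ne k,\ i\ne l),\\
\label{eq:multiply} [e_{ij}(\mu),e_{jk}(\lambda)]&=e_{ik}(\mu\lambda)&&(i\ne k)
\end{align}
which involve only these generators. Let $L\ge 2$ and $L'=\lfloor 3L/2\rfloor$. For $L<\deg\mu\le L'$, choose $h\notin\{i,j\}$ and a factorization $\mu=\alpha\beta$ with $\deg\alpha,\deg\beta\le L$, and substitute
\begin{equation}\label{eq:define}
e_{ij}(\mu):=[e_{ih}(\alpha),e_{hj}(\beta)].
\end{equation}
We claim that each relation of $\Pi(L')$ then has area in $\Pi(L)$ bounded independently of $L$.

We use one identity. Let $u,v,w$ be elements of a group, and let $d=[u,v]$ and $e=[v,w]$. If $[u,w]=[d,e]=[e,w]=1$, then $ueu^{-1}=[dv,w]=e[d,w]=[d,w]e$, so
\begin{equation}\label{eq:assoc}
[u,[v,w]]=[[u,v],w].
\end{equation}

First, any two choices in \eqref{eq:define} are equal at bounded cost. If $\mu=\alpha\beta\gamma$, where $\deg\alpha\beta,\deg\beta\gamma\le L$, and $i,h,h',j$ are distinct, then \eqref{eq:assoc} gives
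$$[e_{ih}(\alpha),e_{hj}(\beta\gamma)]=[e_{ih'}(\alpha\beta),e_{h'j}(\gamma)].$$
The possible first factors are the divisors of $\mu$ with degree between $\deg\mu-L$ and $L$. This move replaces one of them by a multiple or a divisor, and changes the middle index. Given first factors $\alpha$ and $\alpha'$, choose divisors $\alpha_0\mid\alpha$ and $\alpha'_0\mid\alpha'$ of degree $\deg\mu-L\le L/2$. Four moves take us through
$$\alpha,\quad \alpha_0,\quad \operatorname{lcm}(\alpha_0,\alpha_0'),\quad \alpha_0',\quad \alpha'.$$
At least three middle indices are available, so we can end with any of them.

Next, consider \eqref{eq:commute}. Expand each letter of degree greater than $L$ by \eqref{eq:define}, using distinct middle indices outside $\{i,j,k,l\}$. Each letter of one expansion then commutes with each letter of the other in $\Pi(L)$.

Finally, consider \eqref{eq:multiply} with $\deg\mu\lambda>L$. If both factors have degree at most $L$, it is one of the choices in \eqref{eq:define}. If $\deg\mu>L$, write $\mu=\alpha\beta$ with $\deg\alpha=L$, choose $h\notin\{i,j,k\}$, and apply \eqref{eq:assoc} to $e_{ih}(\alpha)$, $e_{hj}(\beta)$, and $e_{jk}(\lambda)$. Its hypotheses are cases of \eqref{eq:commute}, and it gives
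$$[e_{ij}(\mu),e_{jk}(\lambda)]=[e_{ih}(\alpha),e_{hk}(\beta\lambda)]=e_{ik}(\mu\lambda).$$
If $\deg\lambda>L$, factor $\lambda$ instead. This proves the claim.

After $O(\log L)$ such substitutions, each generator of $\Pi(L)$ becomes a word in $\Sigma$ of length polynomial in $L$, and each relation has area polynomial in $L$ in $\Pi(2)$.

For $f=\sum c_\mu\mu\in\Z[X,y]$, let $W_{ij}(f)$ be the resulting word for $\prod_\mu e_{ij}(\mu)^{c_\mu}$, with the factors in a fixed order. By collecting letters with \eqref{eq:commute} and \eqref{eq:multiply}, we see that these words satisfy the Steinberg relations of $\Z[X,y]$. The area of the relation for $f$ and $g$ is polynomial in their degrees, $\|f\|_1$, and $\|g\|_1$. Add the relations $W_{ij}(\varphi)=W_{ij}(y-2)=1$ to $\Pi(2)$.

Suppose that $f$ maps to zero in $R$ and that $\deg f,\|f\|_1\le\ell$. By Lemma~\ref{lem:linear}, in the form proved there over $\Z[X]$, we have $f(X,2)=g_0\varphi$ with $g_0$ of polynomial size. Write the coefficients of $g_0$ in binary and replace powers of $2$ by powers of $y$. This gives a $g$ with polynomial degree and $\|g\|_1$, such that $f=g\varphi+g'(y-2)$ for some $g'$. Since
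$$\|g'\|_1\le\|g'(y-2)\|_1=\|f-g\varphi\|_1,$$
the same bounds hold for $g'$. The Steinberg relations express $W_{ij}(f)$ as
$$[W_{ih}(g),W_{hj}(\varphi)]\,[W_{ih}(g'),W_{hj}(y-2)],$$
so $W_{ij}(f)$ has polynomial area.

For $r\in R$, take a lift to $\Z[X]$ of least size, not involving $x_1,\dots,x_m$ if $r\in\Lambda$. Expand its coefficients in binary to get $\tilde r\in\Z[X,y]$, and let $\short e_{ij}(r)=W_{ij}(\tilde r)$. The lemma follows by applying the previous paragraph to $\tilde r+\tilde s-\widetilde{r+s}$ and $\tilde r\tilde s-\widetilde{rs}$.
\end{proof}

\section{Filling loops}\label{sec:loops}

From now on, $n\ge m+9$. A \emph{Steinberg word} is a word in the letters $e_{ij}(r)$, for $r\in R$, and its \emph{weight} is the sum of $1+|r|$ over its letters. It is \emph{null} if it represents $I\in\SL(n,R)$. For words of weight polynomial in $\ell$, we write $v\approx w$ if $v$ can be transformed to $w$ by polynomially many relations \eqref{eq:steinberg}, with parameters of polynomial size. Whenever we combine polynomially many such equivalences, they will share a single polynomial bound.

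\begin{lemma}\label{lem:uniform}
\leavevmode
\begin{enumerate}
\item A commutator of two elements of $\GL(n,R)$ of size at most $\ell$ is represented by a Steinberg word of bounded length and polynomial weight.
\item If $g\in\SL(n,R)$ has size at most $\ell$, then $g=hb$, where $h\in\SL(n-1,R)$ and $b$ is represented by such a word.
\item If a Steinberg word $w$ of bounded length and weight at most $\ell$ represents an element of $\SL(n-1,R)$, then $w\approx w'$, where $w'$ has polynomial weight and does not use the index $n$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:sr} and parts (1) and (2) of Theorem~\ref{thm:quoted}, commutators in $\GL(n,\cR)$ lie in $E(n,\cR)$, we have $\SL(n,\cR)=\SL(n-1,\cR)E(n,\cR)$, and an element of $\St(n,\cR)$ which maps into $\SL(n-1,\cR)$ comes from $\St(n-1,\cR)$. As in Lemma~\ref{lem:transfer}, choose a worst case for each $\ell$, apply these facts to the resulting sequence, and evaluate at $\ell$. In (3), treat each of the finitely many patterns of indices and signs separately.
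\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:length}]
Let $g\in\SL(n,R)$ have size at most $\ell$. By Proposition~\ref{prop:key},
$$[g]-[\bar g]=\partial\sum_i\epsilon_i[g_i|h_i],\qquad \epsilon_i=\pm1,$$
where the sum has polynomially many terms, each of polynomial size. In the free group on the symbols $[h]$, for $h\in\GL(n,R)$, the words
$$[g][\bar g]^{-1}\quad\text{and}\quad\prod_i\bigl([g_i][h_i][g_ih_i]^{-1}\bigr)^{\epsilon_i}$$
have the same abelianization. So they differ, up to free reduction, by polynomially many transpositions of adjacent letters. Each transposition multiplies a word by a commutator of two letters, conjugated by a subword.

Evaluating in $\GL(n,R)$, we find that $g\bar g^{-1}$ is a product of polynomially many commutators of matrices of polynomial size. By Lemma~\ref{lem:uniform}(1), it is represented by a Steinberg word of polynomial weight. So is $\bar g\in\SL(n,\Lambda)$, by the Euclidean algorithm. Now replace each letter by its shortcut.
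\end{proof}

For each $g\in\SL(n,R)$, we can thus fix a Steinberg word $\omega(g)$ which represents $g$ and has weight polynomial in the size of $g$. We take $\omega(I)$ to be empty and $\omega(e_{ij}(r))$ to be a single letter for $r\ne 0$. If $g\in\SL(n,\Lambda)$, we take $\omega(g)$ to have parameters in $\Lambda$.

\begin{lemma}\label{lem:central}
If $w$ is a null word and $v$ is a Steinberg word, both of weight at most $\ell$, then $wv\approx vw$.
\end{lemma}
\begin{proof}
It is enough to treat a single letter $v=e_{ij}(r)$. Let $\xi$ be an $n\times n$ matrix of indeterminates and let $U=\Z[\xi,(\det\xi)^{-1},\rho]$. Fix a word $W(\xi,\rho)$ which represents the image of $e_{ij}(\rho)\in\St(n,U)$ under the action of $\xi$ in Theorem~\ref{thm:quoted}(4). By naturality, the identities
$$W(I,\rho)=e_{ij}(\rho),\qquad e_{kl}(\sigma)W(\xi,\rho)e_{kl}(\sigma)^{-1}=W(e_{kl}(\sigma)\xi,\rho)$$
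hold in $\St(n,U[\sigma])$. Fix derivations of them. Specializing $\xi$, $\rho$, and $\sigma$ to values of polynomial size gives derivations of bounded length, with parameters of polynomial size.

Every suffix of $w$ represents a matrix of polynomial size. Conjugating by one letter at a time, we obtain
$$we_{ij}(r)w^{-1}\approx wW(I,r)w^{-1}\approx W(I,r)\approx e_{ij}(r).\qedhere$$
\end{proof}

\begin{lemma}\label{lem:constants}
If $w$ is a null word of weight at most $\ell$, then $w\approx w_\Lambda$ for a null word $w_\Lambda$ of polynomial weight whose parameters lie in $\Lambda$.
\end{lemma}
\begin{proof}
We first remove the index $n$. Write $w=y_1\cdots y_L$, and let $g_i$ be the matrix represented by $y_1\cdots y_i$. Write $g_i=h_ib_i$ as in Lemma~\ref{lem:uniform}(2), where the words $b_0$ and $b_L$ are empty. Then $w$ is freely equal to $\prod_ib_{i-1}y_ib_i^{-1}$, and the $i$th factor represents $h_{i-1}^{-1}h_i$. Apply Lemma~\ref{lem:uniform}(3) to each factor. After changing notation, we may assume that each $y_i$ has the form $e_{jk}(r)$ with $j,k<n$ and $r\ne0$.

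Next, we relate words to $2$-chains. For a cell $[g|h]$ of $C_2(\SL(n,R))$, let
$$\kappa[g|h]=\omega(g)\omega(h)\omega(gh)^{-1}.$$
For a chain $c=\sum\epsilon_i\sigma_i$, let $\kappa(c)=\prod\kappa(\sigma_i)^{\epsilon_i}$. The factors are null words. So by Lemma~\ref{lem:central}, for chains of polynomial norm, $\kappa$ is independent of the order of the terms and takes sums to products, up to $\approx$. The free equality
$$\kappa[g|h]\,\kappa[gh|k]=\omega(g)\,\kappa[h|k]\,\omega(g)^{-1}\,\kappa[g|hk]$$
and Lemma~\ref{lem:central} show that $\kappa(\partial c)\approx 1$ for every $3$-chain $c$ of polynomial norm.

The chain $c_w=\sum_i[g_{i-1}|y_i]$ has boundary $\sum_i[y_i]$, and $\kappa(c_w)$ is freely equal to $w$. To make it a cycle, consider a letter $y=e_{jk}(r)$ of $w$. Choose $h<n$ distinct from $j$ and $k$, and let $u=e_{jh}(r)$ and $v=e_{hk}(1)$, so that $uv=yvu$. The chain
$$d_y=[y|vu]+[v|u]-[u|v]$$
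has boundary $[y]$, and $\kappa(d_y)\approx yvu(uv)^{-1}\approx 1$. Thus $z=c_w-\sum_id_{y_i}$ is a cycle of polynomial norm in $C_2(\SL(n-1,R))$, and $\kappa(z)\approx w$.

Since $n-1\ge m+8$, Proposition~\ref{prop:key} gives a chain of polynomial norm in $C_3(\GL(n-1,R))$ with boundary $z-\bar z$. The homomorphism $g\mapsto\diag(g,(\det g)^{-1})$ takes it to a chain of polynomial norm in $C_3(\SL(n,R))$ with the same boundary. Hence $w\approx\kappa(z)\approx\kappa(\bar z)$, and we take $w_\Lambda=\kappa(\bar z)$.
\end{proof}

It remains to fill words over $\Lambda$. The next lemma is a standard consequence of the case $\Lambda=\Z$; see \cite{SW} for homological results of this kind in much greater generality.

\begin{lemma}\label{lem:base}
The group $\Gamma=\SL(n,\Lambda)$ is finitely presented and has polynomially bounded Dehn function.
\end{lemma}
\begin{proof}
If $\Lambda=\F_p$, then $\Gamma$ is finite. The group $\Gamma_0=\SL(n,\Z)$ has at most quartic Dehn function for $n\ge5$, by \cite{Young09,Young13}.

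Let $\Lambda=\Z[1/a]$. Then $\Gamma$ is finitely generated and acts cocompactly on the product $Y$ of the Bruhat--Tits buildings for the primes dividing $a$. This is a proper CAT(0) space, and $\Gamma_0$ is the stabilizer of a vertex $o$. The elements which move $o$ by at most a given distance lie in $F\Gamma_0\cap\Gamma_0F$ for a finite set $F$. It follows, by subdividing a geodesic, that each point at distance $O(\ell)$ from $o$ is within bounded distance of $go$ for some $g$ of word length $O(\ell)$.

Map a loop of length $\ell$ to $Y$ and cone it off with geodesics. Triangulate the resulting disc with $O(\ell^2)$ triangles whose images have bounded diameter. Label the interior vertices by elements $g$ as above, and the boundary by the original loop. If $g$ and $g'$ label adjacent vertices, then $g^{-1}g'=hf$, where $f$ lies in a fixed finite set and $h\in\Gamma_0$ has entries of absolute value $e^{O(\ell)}$. By \cite{LMR}, $h$ has word length $O(\ell)$ in $\Gamma_0$. Use these words for the interior edges.

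Each triangle is now a loop of length $O(\ell)$ whose image in $Y$ is bounded, so it stays within a bounded distance of a coset of $\Gamma_0$. Using $O(\ell)$ relations of bounded length, we can move it to a loop of length $O(\ell)$ in that coset, which has area $O(\ell^4)$. The total area is $O(\ell^6)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By the proof of Theorem~\ref{thm:length}, $\Sigma$ generates $\SL(n,R)$ and $\Sigma_\Lambda$ generates $\SL(n,\Lambda)$. Take the relations of Lemma~\ref{lem:shortcuts}, the relations of a finite presentation of $\SL(n,\Lambda)$ on $\Sigma_\Lambda$, and the relations which equate each letter of $\Sigma$ with its shortcut.

Let $w$ be a word of length at most $\ell$ in $\Sigma$ which represents $I$. Read it as a Steinberg word and apply Lemma~\ref{lem:constants}. Replace every letter in the derivation of $w\approx w_\Lambda$ by its shortcut. By Lemma~\ref{lem:shortcuts}, this transforms $w$, at polynomial cost, into a word in $\Sigma_\Lambda$ of polynomial length which represents $I$. That word has polynomial area by Lemma~\ref{lem:base}. So our finitely many relations present $\SL(n,R)$, and the Dehn function is polynomially bounded.
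\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:embed}]
Such a group $H$ is contained in $\GL(d,A)$, where $A$ is a finitely generated domain over the prime field $k$. After inverting an element, we may assume that $A$ is regular. By Noether normalization, $A$ is finite over a polynomial subring $k[x_1,\dots,x_m]$. Since $A$ is a Cohen--Macaulay domain, it is projective over this subring, and thus free by the Quillen--Suslin theorem.

Restriction of scalars embeds $H$ in $\GL(d',k[x_1,\dots,x_m])$ for some $d'$. As $H$ is finitely generated, its image lies in $\GL(d',R)$, where $R=\Lambda[x_1,\dots,x_m]$ and $\Lambda$ is $\F_p$ or some $\Z[1/a]$. This group embeds in $\SL(n,R)$ for every $n>d'$, and Theorem~\ref{thm:main} applies once $n\ge m+9$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Asch} M. Aschenbrenner, \emph{Ideal membership in polynomial rings over the integers}, J. Amer. Math. Soc. \textbf{17} (2004), 407--441.

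\bibitem{Bass} H. Bass, \emph{$K$-theory and stable algebra}, Publ. Math. IH\'ES \textbf{22} (1964), 5--60.

\bibitem{BEW} M. Bestvina, A. Eskin, and K. Wortman, \emph{Filling boundaries of coarse manifolds in semisimple and solvable arithmetic groups}, J. Eur. Math. Soc. \textbf{15} (2013), 2165--2195.

\bibitem{BORS} J.-C. Birget, A. Yu. Ol'shanskii, E. Rips, and M. V. Sapir, \emph{Isoperimetric functions of groups and computational complexity of the word problem}, Ann. of Math. \textbf{156} (2002), 467--518.

\bibitem{BMW} K.-U. Bux, A. Mohammadi, and K. Wortman, \emph{$\SL(n,\Z[t])$ is not $FP_{n-1}$}, Comment. Math. Helv. \textbf{85} (2010), 151--164.

\bibitem{Carlsson} G. Carlsson, \emph{On the algebraic $K$-theory of infinite product categories}, $K$-Theory \textbf{9} (1995), 305--322.

\bibitem{vdDS} L. van den Dries and K. Schmidt, \emph{Bounds in the theory of polynomial rings over fields. A nonstandard approach}, Invent. Math. \textbf{76} (1984), 77--91.

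\bibitem{Ekedahl} T. Ekedahl, \emph{An infinite version of the Chinese remainder theorem}, Comment. Math. Univ. St. Paul. \textbf{40} (1991), 53--59.

\bibitem{ECHLPT} D. B. A. Epstein, J. W. Cannon, D. F. Holt, S. V. F. Levy, M. S. Paterson, and W. P. Thurston, \emph{Word processing in groups}, Jones and Bartlett, 1992.

\bibitem{Hermann} G. Hermann, \emph{Die Frage der endlich vielen Schritte in der Theorie der Polynomideale}, Math. Ann. \textbf{95} (1926), 736--788.

\bibitem{vdK76} W. van der Kallen, \emph{Injective stability for $K_2$}, Ann. Sci. \'Ecole Norm. Sup. \textbf{9} (1976), 481--515.

\bibitem{vdK77} W. van der Kallen, \emph{Another presentation for Steinberg groups}, Indag. Math. \textbf{39} (1977), 304--312.

\bibitem{vdK80} W. van der Kallen, \emph{Homology stability for linear groups}, Invent. Math. \textbf{60} (1980), 269--295.

\bibitem{KM} S. Krsti\'c and J. McCool, \emph{Presenting $\GL_n(k\langle T\rangle)$}, J. Pure Appl. Algebra \textbf{141} (1999), 175--183.

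\bibitem{LY} E. Leuzinger and R. Young, \emph{Filling functions of arithmetic groups}, Ann. of Math. \textbf{193} (2021), 733--792.

\bibitem{LMR} A. Lubotzky, S. Mozes, and M. S. Raghunathan, \emph{The word and Riemannian metrics on lattices of semisimple groups}, Publ. Math. IH\'ES \textbf{91} (2000), 5--53.

\bibitem{Morris} D. W. Morris, \emph{Bounded generation of $\SL(n,A)$ (after D. Carter, G. Keller, and E. Paige)}, New York J. Math. \textbf{13} (2007), 383--421.

\bibitem{PW} H. Park and C. Woodburn, \emph{An algorithmic proof of Suslin's stability theorem for polynomial rings}, J. Algebra \textbf{178} (1995), 277--298.

\bibitem{Poonen} B. Poonen, \emph{Bertini theorems over finite fields}, Ann. of Math. \textbf{160} (2004), 1099--1127.

\bibitem{Q73} D. Quillen, \emph{Higher algebraic $K$-theory I}, Lecture Notes in Math. \textbf{341}, Springer, 1973, 85--147.

\bibitem{Q76} D. Quillen, \emph{Characteristic classes of representations}, Lecture Notes in Math. \textbf{551}, Springer, 1976, 189--216.

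\bibitem{RWW} O. Randal-Williams and N. Wahl, \emph{Homological stability for automorphism groups}, Adv. Math. \textbf{318} (2017), 534--626.

\bibitem{RS} U. Rehmann and C. Soul\'e, \emph{Finitely presented groups of matrices}, Lecture Notes in Math. \textbf{551}, Springer, 1976, 164--169.

\bibitem{SW} R. Sauer and J. Weis, \emph{Polynomial homological Dehn functions from non-proper actions}, arXiv:2606.25897.

\bibitem{Schrijver} A. Schrijver, \emph{Theory of linear and integer programming}, Wiley, 1986.

\bibitem{Shalom} Y. Shalom, \emph{Bounded generation and Kazhdan's property (T)}, Publ. Math. IH\'ES \textbf{90} (1999), 145--168.

\bibitem{Suslin} A. A. Suslin, \emph{On the structure of the special linear group over polynomial rings}, Math. USSR Izv. \textbf{11} (1977), 221--238.

\bibitem{Vas} L. N. Vaserstein, \emph{On the stabilization of the general linear group over a ring}, Math. USSR Sb. \textbf{8} (1969), 383--400.

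\bibitem{Waldhausen} F. Waldhausen, \emph{Algebraic $K$-theory of spaces}, Lecture Notes in Math. \textbf{1126}, Springer, 1985, 318--419.

\bibitem{Weibel} C. A. Weibel, \emph{The $K$-book}, Grad. Stud. Math. \textbf{145}, Amer. Math. Soc., 2013.

\bibitem{Young09} R. Young, \emph{A polynomial isoperimetric inequality for $\SL(n,\Z)$}, arXiv:0903.2495.

\bibitem{Young13} R. Young, \emph{The Dehn function of $\SL(n;\Z)$}, Ann. of Math. \textbf{177} (2013), 969--1027.

\end{thebibliography}
\end{document}
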